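# Learning Sparse Linear Classifiers under Arbitrary Product Distributions using Residual Screening

Claude

*Autonomous unpublished manuscript*

**Abstract.** In high-dimensional classification, the response often depends on only $k$ of the $p$ covariates. When it is a linear threshold function of them, exhaustive search attains a risk of roughly $k\log(p)/n$ from $n$ observations. Polynomial-time methods of comparable accuracy have relied on Gaussian or log-concave covariates. In this study, the covariates are only assumed to be independent. Their distributions and that of the latent noise are arbitrary and unknown, and nothing is assumed about the sizes of the coefficients. A polynomial-time procedure is developed which alternates between fitting a classifier and screening the unused covariates against its mistakes. Its expected risk is at most $C[R^*+\{k\log(ep/k)+k\log^6n\}/n]$, where $R^*$ is the Bayes risk and $C$ is an absolute constant. For noiseless responses and covariates whose ranges are comparable to their standard deviations, a variant returns a sparse linear classifier with expected risk $O(k\log(ep/k)/n)$. This is shown to be the minimax rate on the uniform Boolean cube, unless it is exponentially small in $k$.

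## 1 Introduction

Binary responses are routinely recorded together with far more covariates than there are observations. A common working assumption is that the response is obtained by thresholding a linear combination of a few covariates. Consider a study with $p$ genetic variants, of which $k$ matter. The covariates are discrete, many are rare, and their effects may differ by orders of magnitude. The same model underlies one-bit compressed sensing and the learning of decision lists. With noiseless responses, a search over all supports reaches error $\epsilon$ from about $k\log(p)/\epsilon$ observations, up to a factor $\log(1/\epsilon)$. Whether so few observations suffice in polynomial time is the problem of attribute-efficient learning (Littlestone 1988; Blum 1990).

For general distributions the problem is unresolved (Klivans and Servedio 2006). The cost of margin-based methods grows with the integer weights of the classifier, which can be as large as $k^{\Omega(k)}$ (Håstad 1994). For Gaussian covariates, Matsumoto and Mazumdar (2024) show that $k/\epsilon$ observations suffice up to logarithmic factors. Zhang (2018) and Zhang et al. (2020) treat isotropic log-concave covariates. These analyses convert angles into misclassification probabilities, which is not possible for discrete covariates. For subgaussian covariates, the bound of Ai et al. (2014) on the coefficient error has a term that does not vanish with $n$. Dirksen and Mendelson (2021) remove such a term by randomizing the threshold, which requires control of the experiment.

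For Boolean covariates, Long and Servedio (2006) obtain sample sizes polynomial in $k$ and $\log p$ under unconcentrated distributions. For general threshold functions their bound is superpolynomial in $1/\epsilon$, as is the weight bound of De et al. (2014). The closest work on the uniform cube is Chandrasekaran et al. (2025), who select influential covariates by their correlations with the response and treat the others as noise. That paper and a later preprint (arXiv:2612.31815) address adversarial contamination, with sample sizes polynomial in $p$ and $1/\epsilon$. We know of no polynomial-time method whose sample size is nearly linear in $k/\epsilon$, even for noiseless responses on the uniform cube.

In this study, such a method is given for **every product distribution**. Theorem 5.1 shows that its output $\hat g$ satisfies
$$
\mathrm E R(\hat g)\le C\left\{R^*+\frac{k\log(ep/k)+k\log^6 n}{n}\right\},\tag{1}
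$$
where $R$ is the misclassification risk and $R^*$ is the Bayes risk. No moment, density, margin or minimum signal condition is imposed, and the link function is unknown. In the noiseless case, $O(\epsilon^{-1}k\{\log(ep/k)+\log^6(2k/\epsilon)\})$ observations therefore suffice. Theorem 5.2 removes the term $k\log^6n$ for noiseless responses and a class of distributions that includes the uniform cube. It also gives a matching lower bound.

The approach follows the iterative screening pattern of Fan and Lv (2008). As in Matsumoto and Mazumdar (2024), only misclassified observations contribute noise, so each round makes the next more accurate. The main new ingredients are a clipped screening statistic and a variance inequality showing that the covariates it misses have little joint effect. The inequality extends the bound of Gotsman and Linial (1994) on the linear Fourier weight of a threshold function. A related extension of noise sensitivity bounds to product spaces is due to Blais et al. (2010). Sources for the fitting steps are given in Section 2.

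Independence is a real restriction, and the distribution-free problem is not addressed here. With noise, (1) approximates the Bayes risk within a constant factor only. Our aim is to determine which rate is attainable in polynomial time, and the constants have not been optimized.

## 2 Classification under the Sparse Threshold Model

### 2.1 Data and model settings

The data are $n$ independent copies of $(X,Y)$, where $X\in\mathbb R^p$ and
$$
Y=\operatorname{sgn}(\beta^\top X+\varepsilon).\tag{2}
$$
Here $\operatorname{sgn}(u)=1$ for $u>0$ and $-1$ otherwise. The vector $\beta$ has at most $k$ nonzero entries, and $X_1,\dots,X_p,\varepsilon$ are independent. The latent noise $\varepsilon$ takes values in $[-\infty,\infty]$ and contains the intercept. A constant $\varepsilon$ gives a noiseless threshold function. Other choices give logistic regression, probit regression and random label flips. Write $R(g)=\mathrm P\{g(X)\ne Y\}$ and $R^*=\inf_gR(g)$. The letters $C$ and $c$ denote positive absolute constants.

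For a set $S$ of covariates, let $Z=(1,X_S)$ and $d=|S|+1$. Let $R_S^*$ be the Bayes risk of predicting $Y$ from $Z$. By independence, $\mathrm E(Y\mid Z)$ is a nondecreasing function of a linear form in $Z$. We say that a pair $(Z,Y)$ follows a *monotone index model* if it has this property and the first coordinate of $Z$ is 1. Two ways of fitting a classifier to $m\ge2$ observations of $(Z,Y)$ are described next.

### 2.2 Hinge loss estimation

Let $\hat v$ be the minimizer of $\sum_{i=1}^m(1-y_iv^\top z_i)_+$ with the smallest Euclidean norm. It is computed by a linear program followed by a convex quadratic program.

**Proposition 2.1.** *For any distribution of $(Z,Y)$, the classifier $\operatorname{sgn}(\hat v^\top Z)$ has expected risk at most $\inf_v\mathrm E(1-Yv^\top Z)_++2d/m$.*

The proof, given in the Appendix, is a version of the leave-one-out argument for support vectors (Vapnik 1998).

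### 2.3 Reweighted estimation

The hinge loss can be large when an omitted covariate has rare, extreme effects. For the general case we reweight the observations by a Forster transform (Forster 2002; Hopkins et al. 2020).

We use the following result of Diakonikolas et al. (2021, Theorem 2.1 and Propositions 2.2–2.3). Given nonzero vectors $z_i\in\mathbb R^d$, $i\in B$, there is a nonzero subspace $V$ containing $b\ge|B|\dim(V)/d$ of them, and these $b$ vectors admit weights $w_i>0$ with
$$
w_i^2z_iz_i^\top\preceq\frac{\dim(V)+1}{b}\sum_{l:z_l\in V}w_l^2z_lz_l^\top .
$$
For rational data, $V$ and the $w_i^2$ are computable in polynomial time.

Round each $w_i$ down to a rational $\omega_i\ge w_i/\sqrt2$, and set all other weights to zero. The orthogonal projection $\Pi$ onto $\{(\omega_iv^\top z_i)_i:v\in\mathbb R^d\}$ then satisfies
$$
\Pi_{ii}\le 4d/|B|.\tag{3}
$$
We fix one rule for choosing $\omega$ from the vectors alone. Set
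$$
\alpha=10^{-4},\qquad \kappa=\frac{\alpha}{18\log(16m/\alpha)},\qquad \nu=\left\lceil\frac{100\log(2m)}{\kappa}\right\rceil,\qquad N=8d\nu,\qquad L=\left\lceil\frac{2\log m}{\alpha^2}\right\rceil .
$$

*A weak score.* Given $(z_i,y_i)$, $i=1,\dots,N$, start with fitted values $F_i=0$ and loads $c_i=0$. Repeat the following step $d$ times.

1. Let $B=\{i:|F_i|\le1/4,\ c_i\le1\}$. If $|B|<N/2$, stop early.
2. Compute $\omega$ and $\Pi$ for $B$, with $\omega_i=0$ outside $B$. Rescale so that $\sum_i\omega_i=\nu$.
3. Draw $u$ from the $2N$ signed columns $\pm\nu\Pi e_j$, with probability proportional to $\exp\{\kappa u^\top(y-F)\}$.
4. Replace $F$ by $F+u/10$ and each $c_i$ by $c_i+u_i^2+\omega_i$.

A training set of size $N-1$ defines a randomized score $h_0(z)$. Insert $(z,1)$ at a uniformly random position, run the steps above, and return the fitted value at that position.

The random draw is the exponential mechanism (McSherry and Talwar 2007). It allows the labels to be reused, as in Dwork et al. (2015). Retiring observations according to their own loads follows Gupta et al. (2010) and Feldman and Zrnic (2021).

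*Combining weak scores.* We use martingale boosting (Long and Servedio 2005), with the balancing and stopping devices of Kalai and Servedio (2005). An observation makes up to $L$ moves of size $\pm1$. It is at node $(t,s)$ if its first $t$ moves have sum $s$. Split the sample into $L$ batches of size $m'=\lfloor m/L\rfloor$. For $t=0,\dots,L-1$, route a new batch through the layers already built, and treat each node of layer $t$ as follows.

1. If fewer than $LN$ observations of either class arrive, make the node a leaf.
2. Otherwise form $L$ disjoint training sets of size $N-1$ from the arrivals, choosing the class of each member by a fair coin. Let $h$ be the average of their weak scores. Let $\hat h_+$ and $\hat h_-$ be the averages of $h$ over $L$ unused arrivals from each class.
3. If $\hat h_+-\hat h_-<4\alpha$, make the node a leaf. Otherwise an observation $z$ at this node makes a random move with mean $h(z)-(\hat h_++\hat h_-)/2$.

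A leaf predicts the majority class among its arrivals. A node $(L,s)$ predicts $\operatorname{sgn}(s)$. Independent random numbers are used throughout the construction. At the end, those needed to route one observation are drawn once and stored. The output is then a fixed function of $Z$, and its expected risk is unchanged.

**Proposition 2.2.** *There is an absolute constant $C_1\ge1$ such that, in every monotone index model with Bayes risk $R_0$, this classifier has expected risk at most $C_1(R_0+d\log^6(m)/m)$.*

The proof is deferred to the Appendix.

## 3 Iterative Covariate Selection

It remains to choose $S$. Section 3.1 defines the screening statistic, and Section 3.2 combines it with either fitting method. Sections 3.3 and 3.4 deal with tuning and implementation. The statistical guarantees are stated and proved in the Appendix.

### 3.1 Screening statistic

Suppose that a set $S$ and a classifier $g$ depending only on $X_S$ are available. Take $m$ new observations $(X_i,Y_i)$ and the covariate vectors $\tilde X_i$ of another $m$. Let
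$$
r_i=\{Y_i-g(X_i)\}/2,\qquad D_{ij}=X_{ij}-\tilde X_{ij},\qquad \psi(u)=\max\{-1,\min(1,u)\}.
$$
For $j\notin S$ and $0<\gamma\le1/24$, define
$$
T_j=\sup_{t\in\mathbb R}\sum_{i=1}^m\left\{r_i\psi(tD_{ij})-\gamma r_i^2\psi^2(tD_{ij})\right\}.\tag{4}
$$
Differencing makes each covariate symmetric, and clipping bounds the contribution of each observation. The supremum finds the scale at which the covariate matters. The quadratic term keeps the null distribution of $T_j$ tight, uniformly in $m$ and in the law of $X_j$.

### 3.2 Computational algorithm

Assume $n\ge12$. Let $m_s=\lfloor2^{-s}n/3\rfloor$, and let $s_0$ be the largest $s$ with $m_s\ge2$.

1. Start with $S=\emptyset$ and $g\equiv1$.
2. For $s=s_0,s_0-1,\dots,1$:
   - Using $2m_s$ new observations, add to $S$ every $j\notin S$ with $T_j>\lambda_s$.
   - Using $m_s$ further observations, refit $g$ on the covariates in $S$ by the method of Section 2.2 or 2.3.
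3. Return $\hat S=S$ and $\hat g=g$.

At most $\sum_s3m_s\le n$ observations are used.

### 3.3 Tuning parameter selection

Take
$$
\gamma=\frac1{24A},\qquad \lambda_s=\left\lceil\frac1\gamma\log\frac{12\cdot2^sp}{\gamma^2k}\right\rceil .
$$
For reweighted estimation, $A=4096C_1$. For hinge loss estimation, $A=128K^2$, where $K$ is the constant in assumption (A2) of the Appendix. If $k$ is unknown, it can be replaced by 1 in $\lambda_s$. The proofs then give the same bounds with $\log(ep)$ in place of $\log(ep/k)$.

### 3.4 Practical considerations

The function maximized in (4) is piecewise quadratic in $t$, with at most $2m+1$ pieces. Thus $T_j$ is computed exactly by sorting. For rational data, both training and evaluation of $\hat g$ take time polynomial in $n$, $p$ and the bit length of the data. Only polynomially many random draws are made, and each can be simulated with exponentially small error. This changes the expected risk by at most $1/n$. The required sample size does not depend on the bit length.

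## 4 Discussion

We have shown that sparse threshold functions can be learned in polynomial time from a nearly optimal number of observations whenever the covariates are independent. The procedure does not have to recover the coefficients, or even the support. It only has to make the joint influence of the omitted covariates small. This is why atoms, rare features and infinite moments cause no difficulty.

Several questions remain. First, the term $k\log^6n$ in (1) comes entirely from the fitting step, and we do not know whether it can always be removed. Second, the classifier of Section 2.3 is not linear. Third, the noise is independent of the covariates, so adversarial labels are not covered. Finally, the constants are large, and no claim is made about numerical performance.

## 5 Appendix

### 5.1 Statistical properties and proofs

**Proof of Proposition 2.1.** Fit $\hat v$ to $m+1$ observations, and let $\Lambda$ be the minimal total hinge loss. By linear programming duality,
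$$
\Lambda=\max\Big\{\sum_i\theta_i:\ 0\le\theta_i\le1,\ \sum_i\theta_iy_iz_i=0\Big\}.
$$
An optimal vertex $\theta$ has at most $d$ fractional coordinates, and hence at most $\Lambda+d$ nonzero ones. By complementary slackness, the primal minimizers form the polyhedron in which $y_iv^\top z_i$ is $\le1$, $=1$ or $\ge1$ according as $\theta_i=1$, $0<\theta_i<1$ or $\theta_i=0$.

Deleting an observation with $\theta_i=0$ preserves complementary slackness, so it only deletes the $i$th constraint of this polyhedron. By the Karush–Kuhn–Tucker conditions and Carathéodory's theorem, at most $d$ constraints certify that $\hat v$ has the smallest norm. Thus all but at most $\Lambda+2d$ observations can be deleted singly without changing $\hat v$, and these satisfy $y_i\hat v^\top z_i\ge1$.

By exchangeability, the expected risk with $m$ observations is at most $(\mathrm E\Lambda+2d)/(m+1)$. Finally, $\mathrm E\Lambda\le(m+1)\inf_v\mathrm E(1-Yv^\top Z)_+$. ∎

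**Proof of Proposition 2.2.** Since $L^4N\le Cd\log^6m$, we may assume $m\ge L^4N$.

Consider first the weak score. By (3), $|\Pi_{ij}|\le1/\nu$ at every executed step. Hence $\|u\|_\infty\le1$ and $\|u\|_2^2\le\nu$, and every $q$ in the range of $\Pi$ satisfies $\|q\|_\infty\le\|q\|_1/\nu$. The vector $\omega$ is in this range because the first coordinate of $z_i$ is 1. Thus $\omega_i\le1$. Both $u$ and $\omega$ vanish outside $B$. Writing $u_t$ for the vector drawn at step $t$, we always have
$$
|F_i|\le\tfrac12,\qquad c_i\le3,\qquad \sum_tu_{t,i}^2\le2,\qquad \sum_ic_i\le2d\nu=N/4.\tag{5}
$$
If the procedure stops early, more than $N/4$ indices therefore have $|F_i|>1/4$, so that $\|F\|_2^2\ge N/64$.

*(i) The effect of one label.* Fix $z_1,\dots,z_N$. The record $\tau$ of the random draws determines all sets, weights and fitted values. Let $y$ and $y'$ differ only at position $i$. Put $x_t=y_iu_{t,i}$, with $x_t=0$ after stopping. Let $\mathrm E_t$ denote expectation under $y$ given the earlier draws.

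Using $e^x\le1+x+x^2$ for $|x|\le1$, the log likelihood ratio of $\tau$ under $y$ against $y'$ is
$$
\sum_t\left\{2\kappa x_t+\log \mathrm E_te^{-2\kappa x_t}\right\}\le2\kappa G,\qquad G=\sum_t(x_t-\mathrm E_tx_t+\mathrm E_tx_t^2).
$$
The same inequality and $|x_t-2x_t^2|\le3|x_t|$ give
$$
\mathrm E_t\exp\{(x_t-2x_t^2)/9\}\le\exp\{(\mathrm E_tx_t-\mathrm E_tx_t^2)/9\}.
$$
Consequently $\exp\{(G-2\sum_tx_t^2)/9\}$ has mean at most 1, and (5) gives $\mathrm Ee^{G/9}\le2$. Under $y$, the log likelihood ratio thus exceeds $\alpha$ with probability at most $2e^{-\alpha/(18\kappa)}\le\delta$, where $\delta=\alpha/(8d)$. It follows that
$$
\mathrm E_yf(\tau)\le e^\alpha\,\mathrm E_{y'}f(\tau)+\delta\qquad\text{whenever }0\le f\le1.\tag{6}
$$

Now let the labels be independent with means $\mu_i$. For $0\le f\le1$, let $f_\pm$ be the mean of $f(\tau)$ when $y_i$ is set to $\pm1$. Then
$$
\mathrm E\{(y_i-\mu_i)f\}=\tfrac12(1-\mu_i^2)(f_+-f_-),
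$$
and (6) gives $|f_+-f_-|\le2\alpha\min(f_+,f_-)+\delta\le2\alpha\mathrm Ef+\delta$. Splitting a signed function into its positive and negative parts, we obtain
$$
|\mathrm E\{(y_i-\mu_i)f(\tau)\}|\le\alpha\,\mathrm E|f(\tau)|+\delta\qquad\text{whenever }|f|\le1.\tag{7}
$$

*(ii) Correlation of the weak score.* Suppose that the observations come from a monotone index model with Bayes risk at most $\alpha$. We claim that an independent observation $(Z,Y)$ satisfies
$$
\mathrm E\{Yh_0(Z)\}\ge5\alpha.\tag{8}
$$

Run the procedure on $N$ observations with their true labels. Let $\mu_i=\mathrm E(y_i\mid z_i)$ and $\mathcal M=\{i:|\mu_i|<1/2\}$. Each index in $\mathcal M$ has conditional Bayes risk above $1/4$, so $\mathrm E|\mathcal M|\le4\alpha N$.

The groups $\{\mu_i\le-1/2\}$, $\mathcal M$ and $\{\mu_i\ge1/2\}$ are strictly ordered by the index of the model. Shifting and rescaling that index gives a vector $v$, depending only on the $z_i$, such that $v^\top z_i$ lies in $(-\infty,-1]$, $[-1,1]$ and $[1,\infty)$ on the three groups, respectively.

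Let $\mathcal G_t$ be the event that step $t$ is executed and its weights satisfy $\sum_{i\in\mathcal M}\omega_i\le\nu/10$. On this event put
$$
q_i=\frac{\omega_iv^\top z_i}{\sum_l\omega_l|v^\top z_l|}.
$$
Then $\Pi q=q$, $\|q\|_1=1$, $\|q\|_\infty\le1/\nu$ and $\sum_{i\in\mathcal M}|q_i|\le1/10$. Since $|F_i|\le1/4$ on $B$,
$$
q^\top(\mu-F)\ge\tfrac14\cdot\tfrac9{10}-\tfrac34\cdot\tfrac1{10}=0.15.
$$
Apply (7), conditionally on the $z_i$, to $f=\nu q_i1_{\mathcal G_t}$, and sum over $i$. This gives
$$
|\mathrm E\{1_{\mathcal G_t}q^\top(y-\mu)\}|\le\alpha+N\delta/\nu=2\alpha.
$$
Because $q^\top(y-F)\le\|\Pi(y-F)\|_\infty$, we conclude that
$$
\mathrm E\{1_{\mathcal G_t}\|\Pi(y-F)\|_\infty\}\ge0.15\,\mathrm P(\mathcal G_t)-2\alpha.
$$

The distribution of each draw has entropy at most $\log(2N)\le\kappa\nu/100$. The conditional mean of $u^\top(y-F)$ is therefore at least $\nu\|\Pi(y-F)\|_\infty-\nu/100$. A step changes $\Psi=y^\top F-\|F\|_2^2/2$ by $u^\top(y-F)/10-\|u\|_2^2/200$. Hence the expected change at step $t$ is at least
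$$
\frac{\nu}{10}\{0.15\,\mathrm P(\mathcal G_t)-0.07\}.
$$

An executed step outside $\mathcal G_t$ adds more than $\nu/10$ to the total load on $\mathcal M$. By (5), there are at most $30|\mathcal M|/\nu$ such steps, and this has mean at most $0.1d$. If $\pi$ is the probability of stopping early, then $\sum_t\mathrm P(\mathcal G_t)\ge d(0.9-\pi)$. The final fitted values thus satisfy
$$
\mathrm E\,y^\top F=\mathrm E\Psi+\tfrac12\mathrm E\|F\|_2^2\ge\frac N{80}(0.065-0.15\pi)+\frac{\pi N}{128}\ge8\alpha N.
$$

For a uniformly random position $I$, this says $\mathrm E(y_IF_I)\ge8\alpha$. By (6) with $f=F_I+1/2$, replacing the input label at $I$ by 1 changes the conditional mean of $F_I$ by at most $3\alpha$. This proves (8).

*(iii) Boosting.* Condition on the layers preceding a node. Let $\rho(z)$ be the probability that $z$ reaches the node, and let $\eta(z)=\mathrm P(Y=1\mid Z=z)$. Put
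$$
a_+=\mathrm E(\rho\eta),\qquad a_-=\mathrm E\{\rho(1-\eta)\},\qquad b=\mathrm E\{\rho\min(\eta,1-\eta)\}.
$$
If training sets are formed, they consist of independent draws from the equal mixture of the two class distributions at the node. Under this mixture the conditional odds are $a_-\eta/\{a_+(1-\eta)\}$. It is therefore a monotone index model, and its Bayes risk is at most $b/\{2\min(a_+,a_-)\}$.

Let $n_\pm$ be the numbers of arrivals and $h_\pm$ the class means of $h$ at the node. By the Chernoff and Hoeffding inequalities and (8), the following statements hold except with probability $9m^{-4}$.

- The counts satisfy $m'a_\pm/2-LN\le n_\pm\le2m'a_\pm+LN$.
- If $h$ is formed, then $|\hat h_\pm-h_\pm|\le\alpha$.
- If $h$ is formed and $b\le2\alpha\min(a_+,a_-)$, then $h_+-h_-\ge6\alpha$.

There are at most $L^2$ nodes in layers $t<L$. With probability at least $1-1/m$, these statements hold at all of them. Assume that they do.

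A leaf contributes at most $2\{\min(n_+,n_-)+LN\}/m'$ to the risk. If it has too few arrivals, this is at most $4LN/m'$. Otherwise it failed the test on $\hat h_+-\hat h_-$, which forces $\min(a_+,a_-)<b/(2\alpha)$. Its contribution is then at most $2b/\alpha+4LN/m'$. An observation reaches at most one leaf, so the values of $b$ over all leaves sum to at most $R_0$.

At every other node with $t<L$, the move $\sigma$ satisfies $\mathrm E(Y\sigma\mid\text{node},Y)\ge\alpha$. Hoeffding's lemma gives $\mathrm E(e^{-\alpha Y\sigma}\mid\text{node},Y)\le e^{-\alpha^2/2}$. Let $s_t$ be the sum of the first $t$ moves. Induction on the layers gives
$$
\mathrm E\left[e^{-\alpha Ys_L}1\{\text{layer }L\text{ is reached}\}\right]\le e^{-\alpha^2L/2}\le1/m,
$$
which bounds the risk from the last layer. The expected risk is therefore at most $2R_0/\alpha+4L^3N/m'+2/m$. As $m'\ge m/(2L)$, the proposition follows. ∎

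The main results use the following assumptions.

**(A1)** Model (2) holds with $X_1,\dots,X_p,\varepsilon$ independent. The vector $\beta$ has at most $k$ nonzero entries, where $1\le k\le p$, and $n\ge12$.

**(A2)** The noise $\varepsilon$ is a real constant. For a known $K\ge1$, each $X_j$ with $\beta_j\ne0$ is supported in a bounded interval whose length is at most $K$ times its standard deviation.

**Theorem 5.1.** *Suppose that (A1) holds and reweighted estimation is used. Then $\mathrm E|\hat S|\le2k$, and*
$$
\mathrm E R(\hat g)\le C\left\{R^*+\frac{k\log(ep/k)+k\log^6n}{n}\right\}.
$$

The constant is the same for all covariate and noise distributions. For example, the theorem covers decision lists of length $k$ over independent bits with arbitrary biases, and one-bit measurements with Cauchy entries. Under (A2) the last term can be removed.

**Theorem 5.2.**

1. *Suppose that (A1) and (A2) hold and hinge loss estimation is used. Then $\hat g$ is a linear classifier, $\mathrm E|\hat S|\le2k$, and*
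$$
\mathrm ER(\hat g)\le C_K\frac{k\log(ep/k)}n,
$$
*where $C_K$ depends only on $K$.*
2. *Let $X$ be uniform on $\{-1,1\}^p$, let $\varepsilon=0$, and suppose that $C2^{-k/2}\le k\log(ep/k)/n\le1$. For every estimator, regardless of running time, there is a $k$-sparse $\beta$ for which the expected risk is at least $ck\log(ep/k)/n$.*

The uniform cube satisfies (A2) with $K=2$. In the stated range, its minimax rate is thus attained in polynomial time. The proofs rest on three lemmas.

**Lemma 5.3.** *Let $\xi_1,\dots,\xi_l$ be independent real random variables, with an independent copy $\tilde\xi$. Let $f=1\{\sum_j\xi_j>a\}$, and let $f^{(j)}$ be its value when $\xi_j$ is replaced by $\tilde\xi_j$. Put $\phi_j=\min(1,|\xi_j-\tilde\xi_j|)$. If $\sum_j\mathrm E\phi_j^2\ge32$, then*
$$
\operatorname{Var}f\le8\sum_j\mathrm E\left[\phi_j1\{f\ne f^{(j)}\}\right].
$$

**Proof of Lemma 5.3.** Let $\mathcal F$ be generated by the unordered pairs $\{\xi_j,\tilde\xi_j\}$. A conditionally independent copy $\xi^*$ of $\xi$ is obtained by replacing each $\xi_j$ by $\tilde\xi_j$ independently with probability $1/2$. In terms of the Hoeffding decomposition $f=\sum_Jf_J$,
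$$
\operatorname{Var}\{\mathrm E(f\mid\mathcal F)\}=\operatorname{Cov}\{f(\xi),f(\xi^*)\}=\sum_{J\ne\emptyset}2^{-|J|}\mathrm Ef_J^2\le\tfrac12\operatorname{Var}f.
$$
Hence $\mathrm E\operatorname{Var}(f\mid\mathcal F)\ge\operatorname{Var}(f)/2$.

Let $Q=\sum_j\phi_j^2$, which is $\mathcal F$-measurable. The triangle inequality for the metric $\min(1,|x-x'|)$ gives $\mathrm E(\phi_j^2\mid\xi)\ge\mathrm E\phi_j^2/4$. Given $\xi$, the $\phi_j^2$ are independent and lie in $[0,1]$, where $e^{-x}\le1-x/2$. Therefore
$$
\mathrm P(Q<1\mid\xi)\le e\,\mathrm E(e^{-Q}\mid\xi)\le e^{-3}<1/8.
$$
Let $\mathcal E$ be the less likely of the events $\{f=0\}$ and $\{f=1\}$. Then $\mathrm P(\mathcal E)\le2\operatorname{Var}f$ and $\operatorname{Var}(f\mid\mathcal F)\le\mathrm P(\mathcal E\mid\mathcal F)$. It follows that
$$
\mathrm E\left[\operatorname{Var}(f\mid\mathcal F)1\{Q\ge1\}\right]\ge\tfrac12\operatorname{Var}f-\mathrm P(\mathcal E,\ Q<1)\ge\tfrac14\operatorname{Var}f.\tag{9}
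$$

Condition on $\mathcal F$, with $Q\ge1$. Then $f$ is a threshold function of $\sum_jb_j\sigma_j$, where $b_j=|\xi_j-\tilde\xi_j|$ and the $\sigma_j$ are independent uniform signs. Let $\iota_j$ be the probability that flipping $\sigma_j$ changes $f$.

Let $J$ consist of all $j$ with $b_j\le1$, together with one index with $b_j>1$ if there is one. Then $\|b_J\|_2\ge1$. Thus $u_j=b_j/\|b_J\|_2\le\phi_j$ for all $j\in J$.

Fix the signs outside $J$, and let $V=\sum_{j\in J}u_j\sigma_j$. Since $\mathrm EV^2=1$ and $\mathrm EV^4\le3$, we have $\mathrm EV_+\ge1/4$. Let $F_V^{-1}$ be the quantile function of $V$. The function $x\mapsto\int_{1-x}^1F_V^{-1}$ is concave, vanishes at 0 and 1, and has maximum $\mathrm EV_+$. Its value at $x=\mathrm Ef$ is $\mathrm E(fV)$. With all moments taken over the signs in $J$, we get
$$
\mathrm E(fV)\ge\tfrac14\min(\mathrm Ef,1-\mathrm Ef)\ge\tfrac14\operatorname{Var}f.
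$$
Averaged over the other signs, the left side equals $\sum_{j\in J}u_j\iota_j/2$. The Efron–Stein inequality, with $J$ treated as one block, now gives
$$
\operatorname{Var}(f\mid\mathcal F)\le2\sum_{j\in J}u_j\iota_j+\tfrac14\sum_{j\notin J}\iota_j\le2\sum_j\phi_j\iota_j.
$$
Substituting this in (9) proves the lemma. ∎

For the next lemma, fix $S$ and a classifier $g$ depending only on $X_S$. Let $r=\{Y-g(X)\}/2$ and $D_j=X_j-\tilde X_j$. Let $Y^{(j)}$ be the response when $X_j$ is replaced by $\tilde X_j$. Define
$$
W_j(t)=r\psi(tD_j),\qquad \Delta_j=\sup_{t\in\mathbb R}\mathrm E\{W_j(t)-2\gamma W_j^2(t)\}\ge0,
$$
and, for $t\ge0$,
$$
\phi_j(t)=\min(1,t|\beta_jD_j|),\qquad I_j(t)=\mathrm E\left[\phi_j(t)1\{Y\ne Y^{(j)}\}\right].
$$

**Lemma 5.4.** *Suppose that (A1) holds, $0<\gamma\le1/24$, $\lambda>0$ and $j\notin S$.*

1. *If $\beta_j=0$, then $\mathrm P(T_j>\lambda)\le12\gamma^{-2}e^{-\gamma\lambda}$.*
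2. *$\Delta_j\mathrm P(T_j\le\lambda)\le(\lambda+4/\gamma)/m$.*
3. *$I_j(t)\le4\Delta_j+8\gamma R(g)\,\mathrm E\phi_j^2(t)$ for all $t>0$.*

**Proof of Lemma 5.4.** (i) Condition on all $r_i$ and $|D_{ij}|$. Let $b_1\ge\dots\ge b_q>0$ be the nonzero values of $|r_iD_{ij}|$. The corresponding signs $\sigma_i$ are independent and uniform.

For $t\ge0$, let $l$ be the number of indices with $tb_i\ge1$. Maximizing the quadratic formed by the remaining terms, the sum in (4) is at most
$$
\sum_{i\le l}(\sigma_i-\gamma)+\frac{V_l^2}{4\gamma},\qquad V_l=\frac{\sum_{i>l}\sigma_ib_i}{(\sum_{i>l}b_i^2)^{1/2}},
$$
with $V_q=0$. For fixed $l$ the two terms are independent. Also $\mathrm Ee^{\gamma(\sigma_i-\gamma)}\le e^{-\gamma^2/2}$, and $\mathrm Ee^{V_l^2/4}\le\sqrt2$ because $V_l$ is 1-subgaussian. Summing over $l$ and over both signs of $t$,
$$
\mathrm Ee^{\gamma T_j}\le2\sqrt2\sum_{l\ge0}e^{-\gamma^2l/2}\le12\gamma^{-2}.
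$$
Markov's inequality completes this part.

(ii) Fix $t$ and write $W=W_j(t)$. Since $|W-\gamma W^2|\le2|W|\le2$,
$$
\mathrm E\exp\left\{-\tfrac\gamma4(W-\gamma W^2)\right\}\le1-\tfrac\gamma4\mathrm E(W-2\gamma W^2).
$$
Apply Markov's inequality to the sum of $m$ copies and optimize over $t$. This gives
$$
\mathrm P(T_j\le\lambda)\le\exp\{-\gamma(m\Delta_j-\lambda)/4\}.
$$
The claim follows from $xe^{-\gamma x/4}\le4/\gamma$ for $x\ge0$.

(iii) Take $W=W_j(t\beta_j)$. Exchanging $X_j$ and $\tilde X_j$ leaves $g$ unchanged and reverses the sign of $D_j$. As $Y$ is nondecreasing in $\beta_jX_j$,
$$
\mathrm EW=\tfrac14\mathrm E\{(Y-Y^{(j)})\psi(t\beta_jD_j)\}=\tfrac12I_j(t).
$$

Let $x_1,x_2,x_3$ be independent copies of $t\beta_jX_j$. Let $y_1,y_2,y_3$ be the corresponding responses, with the other covariates and $\varepsilon$ held in common. Put $\phi_{ab}=\min(1,|x_a-x_b|)$. If $y_1\ne y_3$, then the smallest and the largest of the three copies have different responses. Therefore
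$$
\phi_{12}^21\{y_1\ne g\}\le\phi_{12}^21\{y_3\ne g\}+\sum_{a<b}\phi_{ab}1\{y_a\ne y_b\}.
$$
Since $\phi_{12}$ is independent of $(y_3,g)$, we obtain $\mathrm EW^2\le R(g)\mathrm E\phi_j^2(t)+3I_j(t)$. Thus
$$
\Delta_j\ge(\tfrac12-6\gamma)I_j(t)-2\gamma R(g)\mathrm E\phi_j^2(t),
$$
and $1/2-6\gamma\ge1/4$. ∎

**Lemma 5.5.** *Let $Y=\operatorname{sgn}(a+\xi)$, where $a$ and $\xi$ are independent real random variables, $\mathrm E\xi=0$, and $b=\mathrm E|\xi|/4>0$. Then*
$$
\mathrm E(1-Ya/b)_+\le\mathrm E(Y\xi)/b.
$$

**Proof of Lemma 5.5.** Condition on $a$. If $|a|<b$, the left side is at most 2, while
$$
\mathrm E(Y\xi)=\mathrm E|a+\xi|-a\mathrm EY\ge4b-2|a|\ge2b.
$$
If $|a|\ge b$, the left side is at most $2|a|\mathrm P(Ya<0)/b$. Since $\mathrm E\xi=0$,
$$
\mathrm E(Y\xi)=\mathrm E\{(Y-\operatorname{sgn}a)\xi\}=2\mathrm E[|\xi|1\{Ya<0\}]\ge2|a|\mathrm P(Ya<0).
$$
The inequality holds in both cases. ∎

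**Proof of Theorem 5.1.** By Lemma 5.4(1), a covariate with $\beta_j=0$ enters in round $s$ with probability at most $2^{-s}k/p$. Summing over covariates and rounds gives $\mathrm E|\hat S|\le2k$.

Consider round $s$, and condition on its incoming $S$ and $g$. Let $S^+$ be any possible value of the enlarged set, and put $U=\{j\notin S^+:\beta_j\ne0\}$. For an independent observation, let $f=(1+Y)/2$ and
$$
v(U)=\mathrm E\operatorname{Var}(f\mid X_{U^c},\varepsilon).
$$
We claim that
$$
v(U)\le32\sum_{j\in U}\Delta_j+2048\gamma R(g).\tag{10}
$$

The function $t\mapsto\sum_{j\in U}\mathrm E\phi_j^2(t)$ is continuous and starts at zero. Suppose first that it equals 32 at some $t$. Apply Lemma 5.3 with $\xi_j=t\beta_jX_j$, conditionally on $(X_{U^c},\varepsilon)$. An infinite $\varepsilon$ makes $f$ constant and causes no difficulty. We get $v(U)\le8\sum_{j\in U}I_j(t)$, and (10) follows from Lemma 5.4(3).

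Suppose instead that the function stays below 32. As $t\to\infty$, $I_j(t)$ increases to $\mathrm P(Y\ne Y^{(j)})$. The Efron–Stein inequality bounds $v(U)$ by the sum of these limits. Lemma 5.4(3) again gives (10).

Now $\mathrm E(f\mid X_{S^+})=\mathrm E(f\mid X_{U^c})$. Use $x(1-x)\le\min(x,1-x)\le2x(1-x)$ and the Efron–Stein inequality for the two blocks $X_U$ and $\varepsilon$. This yields
$$
R_{S^+}^*\le2\mathrm E\operatorname{Var}(f\mid X_{U^c})\le2v(U)+2\mathrm E\operatorname{Var}(f\mid X)\le2v(U)+2R^*.
$$

The refitted classifier $g^+$ uses new observations. Let $\ell=\log^6n$. By Proposition 2.2 and (10),
$$
\mathrm E\{R(g^+)\mid S,g,S^+\}\le A\left\{R^*+\sum_{j\in U}\Delta_j+\gamma R(g)+\frac{(|S^+|+1)\ell}{m_s}\right\}.\tag{11}
$$
Given $S$ and $g$, the $\Delta_j$ are fixed. Lemma 5.4(2) therefore gives
$$
\mathrm E\sum_{j\in U}\Delta_j\le k(\lambda_s+4/\gamma)/m_s.
$$

Let $e_s$ be the expected risk after round $s$, and let $e_{s_0+1}\le1$ be the initial risk. Since $A\gamma\le1/4$ and $m_s\ge2^{-s}n/6$,
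$$
e_s\le\tfrac14e_{s+1}+AR^*+C_A\frac{2^sk\{\log(ep/k)+s+\ell\}}n,
$$
where $C_A$ depends only on $A$. Iterate down to $s=1$. The series $\sum_s4^{1-s}2^s(1+s)$ converges, and $4^{-s_0}\le12/n$ by the choice of $s_0$. Hence
$$
e_1\le\tfrac43AR^*+C_A'\frac{k\{\log(ep/k)+\ell\}}n.\tag{12}
$$
Here $A$ is an absolute constant, so the theorem follows. ∎

**Proof of Theorem 5.2.** (i) The bound on $\mathrm E|\hat S|$ is unchanged, and $R^*=0$. It suffices to prove (11) with $A=128K^2$ and $\ell=1$, because (12) then follows as before.

Write $Y=\operatorname{sgn}(a+\xi)$, where $\xi=\sum_{j\in U}\beta_j(X_j-\mathrm EX_j)$ and $a$ is an affine function of $X_{S^+}$. Let $\sigma^2=\operatorname{Var}\xi$. Let $H$ be the infimum of the expected hinge loss over affine functions of $X_{S^+}$.

If $\sigma=0$, the hinge loss of $ta-1$ is $(2-ta)_+1\{a>0\}$ for $t>0$. Letting $t\to\infty$ shows that $H=0$.

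Suppose that $\sigma>0$. By (A2), $\mathrm E\xi^4\le(3+K^2)\sigma^4$, so Hölder's inequality gives $\mathrm E|\xi|\ge\sigma/(2K)$. Also $|\beta_jD_j|\le K\sigma$ for $j\in U$, and hence $|\beta_jD_j|\le K\sigma\phi_j(1/\sigma)$. Exchanging $X_j$ and $\tilde X_j$,
$$
\mathrm E(Y\xi)=\sum_{j\in U}\mathrm E\left[|\beta_jD_j|1\{Y\ne Y^{(j)}\}\right]\le K\sigma\sum_{j\in U}I_j(1/\sigma).
$$
Moreover, $\sum_{j\in U}\mathrm E\phi_j^2(1/\sigma)\le2$. Lemmas 5.5 and 5.4(3) now give
$$
H\le8K^2\sum_{j\in U}I_j(1/\sigma)\le32K^2\sum_{j\in U}\Delta_j+128K^2\gamma R(g).
$$
Together with Proposition 2.1, this proves (11).

(ii) Let $l=\lfloor k/2\rfloor$ and $G=\sum_{j\le l}2^{-j}X_j$. Then $G$ is uniform on the odd multiples of $2^{-l}$ in $(-1,1)$. In particular, $\mathrm P(|G|\le x)\le2x$ for all $x\ge0$.

Form $l$ blocks of size $\lfloor(p-l)/l\rfloor$ from the remaining coordinates. Consider the unit vectors with exactly one nonzero entry, equal to $\pm l^{-1/2}$, in each block. By the Gilbert–Varshamov bound, they contain a set $\mathcal V$ with mutual distances at least $1/2$ and $\log|\mathcal V|\ge ck\log(ep/k)$.

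Put $\eta=c_0k\log(ep/k)/n$ for a small absolute constant $c_0$. For $v\in\mathcal V$, define the $k$-sparse classifier
$$
f_v=\operatorname{sgn}(G+\eta v^\top X).
$$
Let $v\ne w$. By the Paley–Zygmund and Chebyshev inequalities, with probability at least $c$ we have both $|(v-w)^\top X|\ge1/4$ and $|v^\top X|,|w^\top X|\le C$. The variable $G$ is independent of these quantities. Its mesh is at most $\eta/16$ if the constant in the hypothesis is large enough. Hence $\mathrm P(f_v\ne f_w)\ge c\eta$.

Consider a reference law under which $X$ is uniform and $Y$ differs from $\operatorname{sgn}(G)$ with conditional probability $e^{-|G|/\eta}/2$. If $f_v\ne\operatorname{sgn}(G)$, then $|G|\le\eta|v^\top X|$. The Kullback–Leibler divergence of the law of $(X,f_v)$ from the reference law is thus at most
$$
\mathrm Ee^{-|G|/\eta}+\mathrm E\left[(1+|v^\top X|)1\{|G|\le\eta|v^\top X|\}\right]\le6\eta.
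$$

For $v$ uniform on $\mathcal V$, the mutual information between $v$ and the sample is at most $6n\eta\le(\log|\mathcal V|)/4$. The hypothesis forces $k$ to exceed a large constant, so $|\mathcal V|\ge16$. By Fano's inequality, every rule for identifying $v$ fails with probability at least $1/2$.

Apply this to the rule that selects the $f_v$ closest to the estimated classifier in probability of disagreement. Whenever it fails, the classifier has risk at least $c\eta/2$. The expected risk, averaged over $v\in\mathcal V$, is therefore at least a constant multiple of $k\log(ep/k)/n$. ∎
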